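# The deterministic competitive ratio of online bisection is $\tilde\Theta(n^{3/2})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online bisection, $n$ vertices must be kept in two clusters of equal size. A request for two separated vertices costs 1, and so does moving a vertex. Since 2016, the deterministic competitive ratio has been known only to lie between $\Omega(n)$ and $O(n^2)$. We show that it is $n^{3/2}$ up to polylogarithmic factors, and that the same holds for every fixed number of clusters. Our deterministic algorithm also beats the best randomized bound, $\tilde O(n^{7/4})$. It adapts the covering sets that Farach-Colton, Kuszmaul, Sheffield and Westover introduced for memory reallocation. For $\ell$ clusters of size $k$, we also obtain a deterministic ratio $\tilde O(\ell k^4)$ and a randomized ratio $\tilde O((k\ell)^{7/4})$.

## 1. Introduction

In *online balanced partitioning* there are $n=k\ell$ vertices, where $k,\ell\ge2$. A *partition* assigns them to $\ell$ clusters of exactly $k$ vertices each, and an initial partition is given. Each request is a pair of vertices and costs 1 if they lie in different clusters. After each request the algorithm may change its partition, paying 1 per moved vertex. *Online bisection* is the case $\ell=2$.

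An algorithm is $\alpha$-competitive if $\mathrm{ALG}\le\alpha\,\mathrm{OPT}+\beta$ on every request sequence, where $\beta$ depends only on $k$ and $\ell$. For randomized algorithms we use expected cost against an oblivious adversary. As is usual for this problem, running time is not restricted. Logarithms are binary.

### Previous results

- Avin, Loukas, Pacut and Schmid [1] introduced the problem. They gave a deterministic $O(n^2)$-competitive algorithm, and a deterministic lower bound of $\Omega(k)$ holds already for two clusters [1, 2].
- Pacut, Parham and Schmid [11] proved a deterministic lower bound of $\Omega(n)$ for all $k\ge3$.
- For $\ell=2$, Bienkowski and Schmid [4] gave a randomized algorithm with ratio $\tilde O(n^{23/12})$. Their full version improves this to $O(n^{7/4}\log^{1/4}n)$.
- Bienkowski, Böhm, Koutecký, Rothvoß, Sgall and Veselý [3] gave a deterministic ratio of $\ell\cdot2^{O(k)}$.

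To our knowledge, no superlinear lower bound was known, nor a deterministic subquadratic algorithm for bisection. For general $k$ and $\ell$, no subquadratic algorithm was known even with randomization.

### New results

**Theorem 1.** There is a deterministic $O(\ell^2n^{3/2}\log^3n)$-competitive algorithm.

**Theorem 2.** For every $\ell\ge2$, every deterministic algorithm has competitive ratio $\Omega((k/\log k)^{3/2})$.

Thus the deterministic ratio is $\tilde\Theta(n^{3/2})$ for bisection and for every fixed $\ell$. In particular, exact balance is polynomially harder than approximate balance: with clusters of capacity $(1+\varepsilon)k$ and fixed $\varepsilon>0$, Rajaraman and Wasim [12] achieve $O(n\log n)$.

We also improve the bounds for many clusters.

**Theorem 3.** There is a deterministic $O(\ell k^4\log^2n)$-competitive algorithm.

**Theorem 4.** There is a randomized $O(n^{7/4}\log n)$-competitive algorithm for all $k$ and $\ell$.

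Theorem 3 replaces the exponential dependence on $k$ in [3] by a polynomial one, at the price of a factor $\log^2n$.

### Ideas and their sources

The memory allocator of Farach-Colton, Kuszmaul, Sheffield and Westover [8] keeps a small *covering set* of items that can stand in for all others. It handles updates by substitution from this set and occasionally rebuilds everything. That paper also swaps sets of items of nearly equal total size, an idea developed further by Jin [10].

Our items are groups of vertices that must stay together. Balance is exact, so a substitute cannot be slightly smaller than the item it replaces, as it is in [8]. We therefore stock the covering set with copies of the minimal generators of the additive semigroup of item sizes. The main new step is to choose each rebuild so that it maximizes the number of ways to split the free space within this semigroup. A doubling argument then bounds the number of rebuilds. Theorems 3 and 4 use substitution directly, exchanging one item for a set of items of the same total size.

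Rebalancing with frequent small sizes and following a random surviving candidate both appear in [4]. Our use of the pigeonhole principle is in the spirit of Eisenbrand and Shmonin [6]. The profiles of Section 5 are a form of Dyckhoff's one-cut model [5].

## 2. Preliminaries

All our algorithms use the epochs of [1]. At the start of an epoch, every vertex is its own *component*. A request between two components *merges* them. A partition is *valid* if it keeps every component within one cluster. The epoch ends with the first merge after which no valid partition exists.

OPT pays at least 1 in each completed epoch, since it either moves or pays for a request. Our algorithms maintain a valid partition, so they pay for fewer than $n$ requests per epoch. It therefore suffices to bound the movement cost of one epoch. The cost of the final, incomplete epoch goes into $\beta$. A move prescribed before the very first request can be postponed until just after it.

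**Lemma 5.** Suppose that vectors $w_1,\dots,w_Q$ have fewer than $2^Q$ distinct subset sums. Then there are an index $p$ and disjoint sets $I,J\subseteq\{1,\dots,p-1\}$ such that
$$w_p=\sum_{i\in J}w_i-\sum_{i\in I}w_i .$$

*Proof.* Take two distinct index sets with equal sums and remove their intersection. Let $p$ be the largest remaining index. ∎

We use one external result.

**Theorem (Erdős and Graham [7]).** Let $0<a_1<\dots<a_r$ be integers with greatest common divisor 1, where $r\ge2$. Every integer greater than $2a_{r-1}\lfloor a_r/r\rfloor-a_r$ is a nonnegative integer combination of them. In particular, so is every integer that is at least $2a_r^2/r$.

## 3. Proof of Theorem 1

If $\ell\log n>\sqrt n$, the trivial bound of $O(n^2)$ per epoch suffices. Otherwise put
$$S=\left\lceil\frac{\sqrt n}{\ell\log n}\right\rceil$$
and fix an epoch.

### 3.1 Special and ordinary components

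The algorithm *marks* some vertices, and marks last until the end of the epoch. A component is *special* if it contains a marked vertex, and *ordinary* otherwise. Ordinary components will have size at most $S$.

Let $\Gamma$ be the set of nonnegative integer combinations of the sizes of ordinary components. If there are no ordinary components, $\Gamma=\{0\}$. Every ordinary component is a union of earlier ordinary components, so **$\Gamma$ only shrinks over time**.

An *atom* is a positive element of $\Gamma$ that is not a sum of two positive elements of $\Gamma$. Every atom is the size of an ordinary component, and every element of $\Gamma$ is a sum of atoms. When $\Gamma\ne\{0\}$, define
$$\rho=|\Gamma\cap[1,S]|,\qquad F=\frac{2S^2}{\rho}\ge2S,\qquad c(a)=\left\lceil\frac{2\ell F}{a}\right\rceil\ \text{ for each atom }a.$$

**Lemma 6.** Suppose that ordinary components exist and all have size at most $S$. Let $g=\gcd\Gamma$.

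1. Every multiple of $g$ that is at least $F$ belongs to $\Gamma$.
2. If $b\in\Gamma\cap[1,S]$ and $|\Gamma\cap[1,b]|\ge q$, then $F\le4Sb/q$.

*Proof.* (1) The $\rho$ elements of $\Gamma\cap[1,S]$ generate $\Gamma$. The claim is clear if $\rho=1$. Otherwise divide these elements by $g$ and apply the Erdős–Graham theorem.

(2) The translates of $\Gamma\cap[1,b]$ by $0,b,\dots,(\lfloor S/b\rfloor-1)b$ are disjoint subsets of $\Gamma\cap[1,S]$. Hence $\rho\ge q\lfloor S/b\rfloor\ge qS/(2b)$. ∎

At the start of the epoch and after every merge, the algorithm performs the following *cleaning*.

1. If an ordinary component has size greater than $S$, mark one of its vertices.
2. While some atom $a$ is the size of fewer than $2\ell c(a)$ ordinary components, *retire* $a$: mark one vertex in each of these components, and recompute $\Gamma$, $F$ and $c$.

After cleaning we have the **stock invariant**: each atom $a$ is the size of at least $2\ell c(a)$ ordinary components.

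Since $2\ell c(a)>2$, a merge by itself leaves at least one ordinary component of each atom size. Hence **$\Gamma$, $F$ and $c$ change only when a mark is placed**.

**Lemma 7.** The number $D$ of vertices marked in the epoch is $O(\ell\sqrt n\log n)$.

*Proof.* The components marked in step 1 are pairwise disjoint, so there are at most $n/S$ of them.

When an atom is retired it leaves $\Gamma$, because no ordinary component has that size and it is not a sum of smaller elements. So each size is retired at most once.

List the retired sizes in a dyadic interval $[2^i,2^{i+1})$ in reverse order of retirement as $a_1,a_2,\dots$. Just before $a_q$ is retired, $\Gamma$ contains $a_1,\dots,a_q$. Apply Lemma 6(2) with $b=\max(a_1,\dots,a_q)<2a_q$. It gives $F/a_q\le8S/q$. The number of marks placed by this retirement is therefore less than
$$2\ell c(a_q)\le 8\ell^2F/a_q\le64\ell^2S/q.$$
Summing over $q\le S$ and over the $O(\log n)$ dyadic intervals gives
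$$D\le n/S+O(\ell^2S\log^2n)=O(\ell\sqrt n\log n).\qquad∎$$

### 3.2 The covering set

A *pattern* $\sigma$ assigns each special component to a cluster. Its *residual* $z_j$ is $k$ minus the total size of the special components assigned to cluster $j$. The residuals sum to $W$, the total size of the ordinary components. The pattern is *admissible* if every $z_j$ lies in $\Gamma$. The pattern of any valid partition is admissible.

Suppose that ordinary components exist. A *covering set* consists of exactly $c(a)$ ordinary components of size $a$, for each atom $a$. The remaining ordinary components form the *bulk*. The total size of a covering set is $\kappa=\sum_a a\,c(a)$. By the definition of $c$ and the stock invariant,
$$\kappa\ge S\qquad\text{and}\qquad W\ge2\ell\kappa. \tag{1}$$

Fix a pattern $\sigma$, a covering set and a *home* cluster $h$. A valid partition is *tidy* if its pattern is $\sigma$ and each cluster other than $h$ contains covering components of total size at most $2F$.

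**Lemma 8.** Suppose that $\sigma$ is admissible and $z_h\ge\kappa$. Place the bulk components in clusters arbitrarily, and let $r_j$ be $z_j$ minus the total size of the bulk in cluster $j$. Then there is a tidy partition whose bulk placement is obtained by moving total size at most $\sum_{j\ne h}(|r_j|+2F)$.

*Proof.* We update the numbers $r_j$ as components move.

First, for each $j\ne h$, move bulk components from $j$ to $h$ until $r_j\ge F$ or $j$ contains no bulk. In the latter case $r_j=z_j$. Now $r_j\ge0$ for all $j\ne h$.

Second, for each $j\ne h$, move bulk components from $h$ to $j$ while $r_j>2F$. Such a component is always available, because the bulk in $h$ has total size
$$(W-\kappa)-\sum_{i\ne h}(z_i-r_i)=z_h-\kappa+\sum_{i\ne h}r_i>0 .$$
Bulk components have size at most $S\le F$, so each such move leaves $r_j\ge F$.

Now each $r_j$ with $j\neq h$ lies in $[0,2F]$. It either equals $z_j$ or is a multiple of $g$ that is at least $F$. In both cases $r_j\in\Gamma$, by admissibility or by Lemma 6(1).

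Write each of these $r_j$ as a sum of atoms. Altogether, atom $a$ is used at most $2\ell F/a\le c(a)$ times. So we can fill each cluster $j\ne h$ exactly with covering components and put the remaining ones in $h$. Every other cluster then has $k$ vertices, and hence so does $h$.

Finally, a cluster that gives up bulk in the first step ends that step with $r_j<F+S\le2F$, so it receives none in the second. Each $r_j$ thus changes monotonically and ends in $[0,2F]$. This gives the bound on movement. ∎

By (1), the largest residual of any pattern is at least $2\kappa$. So by Lemma 8, after cleaning, a valid partition exists if and only if an admissible pattern exists. This also holds when there are no ordinary components, since an admissible pattern is then itself a valid partition.

### 3.3 The algorithm

For $z\in\Gamma$ and an admissible pattern $\sigma$, define
$$P(z)=\{y\in\Gamma:\ z-y\in\Gamma\},\qquad \Phi(\sigma)=\prod_{j=1}^{\ell}|P(z_j)|.$$
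Note that $1\le\Phi(\sigma)\le(k+1)^\ell$.

The epoch is divided into *rounds*. Each round begins with a **rebuild**, which costs at most $n$:

- Choose an admissible pattern maximizing $\Phi$. If there is none, the epoch is over.
- If ordinary components exist, let $h$ be a cluster of largest residual, choose a covering set, and move to a tidy partition. Otherwise move to the partition given by the pattern.

When an ordinary component merges with a special one, we say that it is *absorbed*. The pattern keeps the enlarged special component in its old cluster, whose residual falls accordingly.

After each merge and the subsequent cleaning, the round ends if one of the following conditions holds. The first that holds is the *type* of the round.

- **(a)** Both merged components were special, or the cleaning placed a mark.
- **(b)** The total size absorbed in this round exceeds $S$.
- **(c)** The pattern is no longer admissible.

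Otherwise the algorithm performs a **repair**:

1. If a component was absorbed, move it to the cluster of the component that absorbed it. If two ordinary components merged, move their union to $h$ as bulk.
2. Replace each covering component that took part in the merge by a bulk component of the same size. One exists by the stock invariant.
3. Apply Lemma 8 to the current placement of the bulk.

Lemma 8 applies in step 3. Indeed, $\kappa$ has not changed since the rebuild, the pattern is admissible, and $z_h\ge2\kappa-S\ge\kappa$.

**Lemma 9.** All repairs in the epoch together cost $O(n^{3/2})$.

*Proof.* Consider one repair and a cluster $j\ne h$. Before the merge, $r_j$ was the total size of the covering components in $j$, so $0\le r_j\le2F$. By the start of step 3, $z_j$ has fallen by at most $S$, and the bulk in $j$ has lost at most four components and gained none. Hence $|r_j|\le2F+4S\le4F$, and step 3 moves bulk of total size $O(\ell F)$.

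A covering component moves only if it is one of the at most two replacements, or lies outside $h$ in the old or the new tidy partition. These components have total size at most $2S+4\ell F$. Step 1 costs at most $S$. So the repair costs $O(\ell F)$.

Let $N$ be the number of ordinary components. The smallest of them has size at most $n/N$, so Lemma 6(2) with $q=1$ gives $F\le4Sn/N$. The number $N$ never increases, and it falls with every merge that is followed by a repair. The total cost is therefore
$$O\Big(\sum_{N=1}^n\frac{\ell Sn}{N}\Big)=O(\ell Sn\log n)=O(n^{3/2}).\qquad∎$$

### 3.4 Counting rounds

The number of special components grows only through marks, and it falls when two of them merge. So there are at most $2D$ rounds of type (a). Each vertex is absorbed at most once, so there are at most $n/S$ rounds of type (b).

**Lemma 10.** There are $O(\ell(D+1)\log^2n)$ rounds of type (c).

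*Proof.* For a rebuild at time $t$, write $\Gamma_t$ and $P_t$ for $\Gamma$ and $P$ at that time, and $\Phi_t$ for the maximum of $\Phi$.

**Step 1: $\Phi_t$ never increases.** Let $s\le t$ be rebuild times. Let $\sigma$ be the pattern chosen at time $t$, with residuals $z_j$. Let $U_j$ be the set of vertices that were in ordinary components at time $s$ and, at time $t$, lie in special components assigned to $j$. Then $U_j$ is a union of ordinary components of time $s$. Call the total size of any subfamily of these components a *part* of $U_j$.

Each special component of time $s$ lies within one of time $t$. So $\sigma$ induces a pattern $\sigma'$ at time $s$, with residuals $z_j+|U_j|$.

If $q$ is a part of $U_j$, then both $q$ and $|U_j|-q$ belong to $\Gamma_s$. Since $\Gamma_t\subseteq\Gamma_s$,
$$P_t(z_j)+q\ \subseteq\ P_s(z_j+|U_j|). \tag{2}$$
The pattern $\sigma'$ is admissible at time $s$, and (2) with $q=0$ gives $\Phi_s\ge\Phi_t$.

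**Step 2: many rounds of type (c) halve it.** Let $Q=\lfloor D\log(n+1)\rfloor+1$. Take any $Q$ rounds of type (c), numbered $1,\dots,Q$ in time order, and let $s$ be the start of the first.

Whenever a component $A$ is absorbed, credit $|A|$ to one marked vertex of the absorbing component. Let $w_i\in\mathbb Z_{\ge0}^D$ record the credits given in round $i$, with one coordinate for each vertex marked in the epoch. The total credit is at most $n$, so these vectors have at most $(n+1)^D<2^Q$ subset sums. Lemma 5 gives
$$w_p=\sum_{i\in J}w_i-\sum_{i\in I}w_i,\qquad I,J\subseteq\{1,\dots,p-1\}. \tag{3}$$

Let $t$ be the start of round $p$, and use the notation of Step 1. During round $p$ no mark is placed and no two special components merge. The round has type (c), so there is a cluster $j$ such that the total size $\delta$ absorbed into $j$ during the round satisfies
$$z_j-\delta\notin\Gamma_t. \tag{4}$$

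Let $X$ be the set of vertices that are marked at time $t$ and that $\sigma$ assigns to $j$. Sum the coordinates of (3) over $X$. This gives $\delta=q_J-q_I$, where $q_I$ and $q_J$ are the total credits given to $X$ in the rounds of $I$ and of $J$.

The components behind these credits were absorbed between times $s$ and $t$. They are pairwise disjoint, they lie in $U_j$, and each is a union of ordinary components of time $s$. Hence $q_I$ and $q_J$ are parts of $U_j$.

The translates $P_t(z_j)+q_I$ and $P_t(z_j)+q_J$ are disjoint. Otherwise $\delta=y-y'$ for some $y,y'\in P_t(z_j)$, and then
$$z_j-\delta=(z_j-y)+y'\in\Gamma_t,$$
contradicting (4).

By (2), both translates lie in $P_s(z_j+|U_j|)$. This set therefore has at least $2|P_t(z_j)|$ elements. Using (2) with $q=0$ for the other clusters, we get $\Phi_s\ge2\Phi_t$.

**Step 3: counting.** Split the rounds of type (c) into consecutive groups of $Q$. By Steps 1 and 2, each full group at least halves $\Phi_t$. So there are at most $\ell\log(k+1)$ full groups. ∎

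By Lemmas 7 and 10, the epoch has $O(\ell^2\sqrt n\log^3n)$ rounds. Each rebuild costs at most $n$, and Lemma 9 bounds the repairs. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

We construct about $\sqrt{k/\log k}$ families of partitions that are far from one another. For each family there is a request that is separated only in that family. An offline strategy can accommodate this request with one swap. The online algorithm must keep paying for requests or move to another family.

### 4.1 Blocks

Let $k$ be sufficiently large. Put $T=2^d$ and $H=8T^2$, where $d$ is the largest integer for which $4(d+1)H\le k$. Then $T=\Theta(\sqrt{k/\log k})$.

Set aside one vertex $u$ and divide the others into the following *blocks*.

| Block | Size |
|---|---|
| $G_j$, for $0\le j<T$ | $2(T+j)$ |
| $C_i$, for $0\le i<d$ | $H+2^{i+1}$ |
| $C_i'$, for $0\le i<d$ | $H$ |
| $R$ | $k-dH-4T+2$ |
| $L$ | $k-dH-3T^2+3T-1$ |
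| $\ell-2$ filler blocks | $k$ each |

The blocks $G_j$ have total size $3T^2-T$. The blocks $C_i$ and $C_i'$, which we call *heavy*, have total size $2dH+2T-2$. So $u$ and the non-filler blocks contain exactly $2k$ vertices. Also $|L|,|R|\ge k-(d+1)H\ge3k/4$, and in particular $|R|-1\ge H$.

Call a partition *intact* if it keeps every block within one cluster.

**Lemma 11.** In an intact partition, the cluster of $R$ contains exactly one block $G_j$ and does not contain $u$. Call $j$ the *index* of the partition. Two intact partitions with different indices differ on at least $H$ vertices.

*Proof.* The cluster of $R$ has no room for $L$ or for a filler block. Suppose it contains $b$ heavy blocks. Let $e\in[0,2T-2]$ be the sum of $2^{i+1}$ over the blocks $C_i$ in it. Let $y$ be the total size of the blocks $G_j$ in it, and let $\epsilon\in\{0,1\}$ indicate whether it contains $u$. Then
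$$bH+(e+y+\epsilon)=dH+(4T-2).$$
Both bracketed terms lie in $[0,H)$, so $e+y+\epsilon=4T-2$.

Since $e$ and $y$ are even, $\epsilon=0$. Thus $2T\le y\le4T-2$, so exactly one block $G_j$ is present, and $e=2(T-1-j)$.

Partitions with different indices have different values of $e$. So some $C_i$ shares a cluster with $R$ in one of them but not in the other. Then $C_i$ or $R$ changes cluster, and both have size at least $H$. ∎

For each $j$, define an intact partition $x_j$ of index $j$ as follows. Cluster 1 contains $R$ and $G_j$. For each $i$, it also contains $C_i$ if bit $i$ of $T-1-j$ is 1, and $C_i'$ otherwise. Cluster 2 contains $u$ and the remaining non-filler blocks. Each filler block has its own cluster.

### 4.2 The requests

Choose a *centre* vertex in each block. Given a deterministic algorithm, issue $m$ requests by the following rule.

- If its current partition is not intact, request the centre of some block together with a vertex of that block that is separated from it.
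- If its current partition is intact with index $j$, request $u$ together with the centre of $G_j$.

By Lemma 11, the algorithm pays for every request.

*Label* each request with the index of the most recent intact partition in which the algorithm served a request, counting the current request. Requests before the first such partition have no label. A *period* is a maximal run of requests with the same label. If there are $p$ periods, Lemma 11 and the triangle inequality give
$$\mathrm{ALG}\ge m+(p-1)H. \tag{5}$$

### 4.3 The offline cost

For each index $j$ and each non-centre vertex $v\in R$, let $x_j^v$ be $x_j$ with $u$ and $v$ exchanged. The offline strategy $(j,v)$ serves the requests labelled $j$ in $x_j^v$, and all other requests in $x_j$. There are $T(|R|-1)\ge TH$ strategies. Each has a start-up cost of at most $n+1$. We bound the average of their remaining costs.

- **Movement.** Strategy $(j,v)$ pays at most 4 per period labelled $j$. The average is at most $4p/T$.
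- **Requests within a block.** Strategy $(j,v)$ pays only if the request is labelled $j$ and pairs $v$ with the centre of $R$. So at most one strategy pays for each request, and the average total is at most $m/(TH)$.
- **Requests for $u$ and the centre of $G_j$.** Such a request is labelled $j$. The strategies $(j,v)$ have both vertices in cluster 1, and all other strategies have both in cluster 2. No strategy pays.

Together with (5), this gives
$$\mathrm{OPT}\le\frac{m+4pH}{TH}+n+1\le\frac{4\,\mathrm{ALG}}{TH}+n+3.$$
Since $\mathrm{ALG}\ge m$ and $m$ is arbitrary, the competitive ratio is at least
$$TH/4=2T^3=\Omega\big((k/\log k)^{3/2}\big).\qquad∎$$

## 5. Many clusters

### 5.1 Plans and substitution

A *plan* is a forest of $\ell$ full binary trees whose leaves are the current components. The *size* of a node is the total size of the leaves below it, and every root must have size $k$. Putting tree $j$ in cluster $j$ gives a valid partition. Conversely, every valid partition arises from a plan.

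The *type* of an internal node is the pair $(a,b)$ of its children's sizes, with $a\le b$. The type of a merge is defined in the same way. Let $E$ be the set of types with $a+b\le k$, so $|E|\le k^2$. The *profile* $v\in\mathbb Z_{\ge0}^E$ of a plan counts its internal nodes by type.

**Lemma 12.** Suppose that a merge has type $e=(a,b)$ and that the plan has a node of type $e$. Then the plan can be updated at cost at most $2(a+b)$, so that its profile changes only by decreasing $v(e)$ by one.

*Proof.* Let $A$ and $B$ be the merged components, of sizes $a$ and $b$, and let $x$ be a node of type $e$. A leaf and a subtree of the same size are either identical or disjoint. Exchanging them preserves the size of every node.

Exchange $B$ with a child subtree of $x$ of size $b$. Then exchange $A$ with the other child subtree of $x$. Now $A$ and $B$ are the children of $x$, and we contract $x$ to the leaf $A\cup B$. ∎

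Let $m\in\mathbb Z_{\ge0}^k$ count the current components by size, and let $\mathbf e_1,\dots,\mathbf e_k$ be the unit vectors. Let $M$ be the matrix whose column for type $(a,b)$ is $\mathbf e_a+\mathbf e_b-\mathbf e_{a+b}$. A merge subtracts the corresponding column from $m$.

**Lemma 13.** A vector $v\in\mathbb Z_{\ge0}^E$ is the profile of a plan if and only if $Mv=m-\ell\mathbf e_k$.

*Proof.* Take the components, $\ell$ root slots of size $k$, and $v(a,b)$ internal nodes of size $a+b$ with child slots of sizes $a$ and $b$. The equation says that, for each size, the number of slots equals the number of leaves and internal nodes. This holds in any plan.

Conversely, if it holds, match the leaves and internal nodes to slots of their own size. Sizes increase strictly from child to parent, so there are no cycles and the result is a plan. ∎

### 5.2 Proof of Theorem 3

Each round starts by moving to a plan whose profile maximizes
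$$\Psi(v)=\prod_{e\in E}(v(e)+1).$$
If no plan exists, the epoch is over. Merges are handled by Lemma 12. The round ends with the first merge for which the plan has no node of the required type. All applications of Lemma 12 in an epoch cost at most $2kn$ together, so it remains to count rounds.

Ignore the last round of the epoch. Let $v_i$ be the profile chosen in round $i$. Let $w_i$ count the merges of that round by type, including its final merge. If the final merge has type $e$, then $w_i(e)=v_i(e)+1$. Hence
$$\Psi(v_i+w_i)\ge2\Psi(v_i). \tag{6}$$
By Lemma 13, for $s\le p$ the vector $v_p+\sum_{i=s}^{p-1}w_i$ was a profile at the start of round $s$. In particular, $\Psi(v_i)$ never increases.

Take $Q=\lfloor k\log(3n+1)\rfloor+1$ consecutive rounds, starting with round $s$. Every subset sum of their vectors $Mw_i$ lies in $[-n,2n]^k$. By Lemma 5, there are a round $p$ among them and sets $I,J\subseteq\{s,\dots,p-1\}$ such that $M\Delta=0$, where
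$$\Delta=w_p+\sum_{i\in I}w_i-\sum_{i\in J}w_i .$$

The vector $v_p+\sum_{i=s}^{p-1}w_i+\Delta$ is at least $v_p+w_p$ in every coordinate. By Lemma 13, it too was a profile at the start of round $s$. So (6) gives $\Psi(v_s)\ge2\Psi(v_p)$.

Every profile has $1\le\Psi\le n^{k^2}$. There are therefore $O(Qk^2\log n)=O(k^3\log^2n)$ rounds, and each rebuild costs at most $n=k\ell$. ∎

### 5.3 Proof of Theorem 4

Put $S=\lceil n^{1/4}\rceil$. We construct a set $\mathcal G$ of deterministic online strategies for one epoch, with three properties.

1. Each strategy maintains a valid partition at cost $O(\sqrt n)$ per merge, until it *fails*.
2. After any sequence of merges for which a valid partition still exists, some strategy has not failed.
3. $\log|\mathcal G|=O(n^{3/4}\log n)$.

Given $\mathcal G$, order it uniformly at random and always follow the first strategy that has not failed. The $i$-th strategy is followed only if it survives strictly longer than all earlier ones, which has probability at most $1/i$. So we follow at most $1+\ln|\mathcal G|$ strategies in expectation. Each switch costs at most $n$, so the expected cost of the epoch is $O(n^{7/4}\log n)$.

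**Case $k\le\sqrt n$.** There is one strategy for each profile of a plan on singletons. It starts from a fixed plan with that profile and applies Lemma 12 at every merge. It fails when the required node is missing. Property 1 holds because each merge costs at most $2k$.

For property 2, take a partition that is valid after the given merges. The merge history of each component is a binary tree. Join the trees within each cluster arbitrarily. This gives a plan on singletons whose profile has enough nodes of every type, so the strategy with this profile has not failed.

For property 3, consider the subforest of a plan formed by the nodes of size greater than $S$. Its leaves represent disjoint vertex sets, so there are at most $n/S$ of them. Hence at most $n/S$ nodes have two children of size greater than $S$. A profile is determined by the types of these nodes and by the counts of the at most $kS$ types $(a,b)$ with $a\le S$. Thus
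$$|\mathcal G|\le(k^2+1)^{n/S}\,n^{kS},$$
which gives property 3.

**Case $k>\sqrt n$.** Now $\ell<\sqrt n$. Call a component *small* if its size is at most $S$, and *large* otherwise. A strategy never moves a large component. It keeps the small components as the leaves of a forest of full binary trees, each of size at most $S$ and each within one cluster. A strategy is specified by:

- the number of trees of each size in each cluster;
- the number of internal nodes of each type;
- a list of $\lfloor n/S\rfloor$ clusters.

We keep only those specifications whose counts are realized by a forest on singletons with $k$ vertices per cluster. The strategy starts from a fixed such forest. Then
$$|\mathcal G|\le(n+1)^{\ell S+S^2}\,\ell^{\,n/S},$$
which gives property 3.

A merge whose result is small is handled as in Lemma 12. This preserves the size and the cluster of every tree.

A merge whose result is large has a *destination* cluster. If a participant is large, the destination is its cluster. If both are small, the destination is the next cluster in the list; this happens at most $n/S$ times. Each small participant is exchanged with a whole tree of the same size in the destination, and is then removed from the forest.

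The strategy fails if a required node or tree is missing, or if two large participants lie in different clusters. Each merge costs $O(S)$, which gives property 1.

For property 2, let $x$ be a partition that is valid after the given merges. Among all small components that have existed, the inclusion-maximal ones partition the vertices. Take their merge histories as trees, placed according to $x$. List the clusters in $x$ of the large components formed from two small ones, in order of formation.

The strategy with this specification keeps every large component in its cluster of $x$. Each node or tree that it consumes corresponds to a distinct node of the same type, or a distinct tree of the same size and cluster, in the history forest. So it has not failed. ∎

## 6. What remains open

For deterministic bisection, a polylogarithmic gap remains between $\Omega((n/\log n)^{3/2})$ and $O(n^{3/2}\log^3n)$. We do not determine the randomized ratio, for which the best known lower bound is $\Omega(\log n)$ [9]. We also do not claim that Theorems 3 and 4 are tight.
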